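\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\ring}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fP}{\mathfrak P}
\newcommand{\p}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\vol}{\mathfrak v}
\newcommand{\norm}{\textnormal{Nr}}
\newcommand{\trace}{\textnormal{Tr}}

\begin{document}

\title[One fifteen theorem for all fields]{Is there one fifteen theorem for all totally real fields?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a positive definite integral quadratic form $f$ over a totally real field $C$-reduced if $f-C\ell^2$ is not positive definite for any nonzero integral linear form $\ell$. We show that there is an absolute constant $C$ such that, over every totally real field and for every $n\ge2$, a form which represents the $C$-reduced forms of rank $n$ represents all forms of rank $n$. For $n\ge3$ one can take $C=2$, apart from finitely many pairs of a field and a rank. The case $n=2$ uses the recent zero-free half-plane for Hecke $L$-functions. The resulting criterion sets have determinants of norm at most $(Cn)^{dn}\Delta^n$ over a field of degree $d$ and discriminant $\Delta$, and the exponent of $\Delta$ is best possible. For $n=1$ we show that no such constant $C$ exists.
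\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field of degree $d$ and discriminant $\Delta$. A positive definite integral quadratic form over $F$ is \emph{$n$-universal} if it represents all such forms of rank $n$. A set of forms of rank $n$ is an \emph{$n$-universality criterion set} if representing its members is enough to guarantee $n$-universality. The model is the fifteen theorem of Conway and Schneeberger \cite{bh}: over $\z$, the forms $ax^2$ with $a\le15$ make up a criterion set. Criterion sets over $\z$ have also been found for a few other ranks, for instance $n=2$ in \cite{kko1} and $n=8$ in \cite{oh}.

Finite criterion sets always exist. This was proved over $\z$ by Kim, Kim and Oh \cite{kko2} and over every $F$ by Chan and Oh \cite[Theorem 5.7]{co}, but the proofs do not say what the sets are. For $n=1$, an explicit bound is asked for in \cite[Question 6.2]{kkr}, and it is shown in \cite{kmvy} that the integers of norm at most $\exp((24\Delta)^{476})$ suffice when $F$ is quadratic and $\Delta\ge1641$. For $n\ge3$ the sizes of the criterion sets tend to infinity with $F$ \cite{pvyy}, and for $n\ge 2$ we know of no explicit criterion in the literature that covers infinitely many fields.

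The fifteen theorem can be phrased so that it makes sense for all $F$ and $n$. Say that a positive definite form $f$ is \emph{$C$-reduced} if $f-C\ell^2$ is not positive definite for any nonzero integral linear form $\ell$. There are only finitely many classes of such forms in each rank, and over $\z$ the form $ax^2$ is $C$-reduced exactly when $a\le C$. So we may ask:
\begin{quote}
$(*)$ \quad Is there a constant $C$, independent of $F$ and $n$, such that the $C$-reduced forms of rank $n$ make up an $n$-universality criterion set?
\end{quote}

We show that the answer is yes for $n\ge2$ (Theorem \ref{main}). For $n\ge3$, the constant $C=2$ already works for all but finitely many pairs $(F,n)$ (Theorem \ref{higher}). It follows that $n$-universality is decided by the forms whose determinant has norm at most $(Cn)^{dn}\Delta^n$, and the exponent of $\Delta$ cannot be lowered (Corollary \ref{det} and Proposition \ref{sharp}). Perhaps surprisingly, the answer is no for $n=1$, the rank in which the question originates (Theorem \ref{unary}). Throughout, ``integral'' means classically integral, and forms on nonfree modules are allowed, so we work with lattices.

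The proof has two parts. First, we subtract squares from a lattice until it is reduced, as in \cite{bi,ky2}. We then represent what was subtracted in an orthogonal complement, an idea that goes back to \cite{kko2,co}. This succeeds in any lattice with enough mutually orthogonal vectors of one small length. Second, we show that representing the reduced lattices forces such vectors to exist, uniformly in $F$. For $n\ge3$ this comes mainly from a count of codes over the integers of $F$ modulo $2$. For $n=2$ there is no room for codes, and we use prime ideals of small norm in two different ways, according as the root discriminant of $F$ is large or small.

These prime ideals are supplied by the zero-free half-plane for Hecke $L$-functions in the recent preprints \cite{oa,liu}. It is stated as (Z) in Section \ref{binarysec}, and only the assertions for $n=2$ in Theorem \ref{main} and Corollary \ref{det} depend on it.

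\section{Preliminaries}

We follow the terminology of \cite{om}. Let $\ring$ be the ring of integers of $F$ and $\fd$ its different. We write $\norm$ for the absolute norm of an element or an ideal, and $\trace$ for the absolute trace. The notations $\alpha\prec\beta$ and $\alpha\preceq\beta$ mean that the inequality holds in every real embedding. We often use the fact that an algebraic integer is zero if all its conjugates have absolute value less than $1$.

A \emph{lattice} is a positive definite $\ring$-lattice $L$ with $B(L,L)\subseteq\ring$, where $B(x,x)=Q(x)$. Its dual is $L^\#$ and its volume is $\vol(L)$. A \emph{root} of $L$ is a vector $w\in L$ with $Q(w)=2$.

\begin{defn}
Let $C\ge2$. A lattice $N$ is $C$-reduced if there is no nonzero $z\in N^\#$ with $Q(z)\prec1/C$.
\end{defn}

The linear forms $N\to\ring$ are the maps $x\mapsto B(x,z)$ with $z\in N^\#$, so by the Cauchy--Schwarz inequality this agrees with the definition in the introduction. A $C$-reduced lattice is $C'$-reduced for $C'\ge C$, and any given lattice is $C$-reduced when $C$ is large. Unimodular lattices are $2$-reduced, and orthogonal sums of $C$-reduced lattices are $C$-reduced. Hence a lattice which represents all $C$-reduced lattices of rank $n$ also represents those of smaller rank.

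\begin{lem}\label{volume}
If $N$ is $C$-reduced of rank $n$, then $\norm(\vol(N))\le(Cn)^{dn}\Delta^n$. In particular, such lattices fall into finitely many isometry classes.
\end{lem}
\begin{proof}
With respect to $\trace\circ Q$, the covolume of $N^\#$ is $\Delta^{n/2}\norm(\vol(N))^{-1/2}$. The region $Q(z)\prec1/C$ contains an open cube of side $2(Cn)^{-1/2}$ centered at the origin. Minkowski's theorem gives the bound, and the finiteness follows from \cite[\S103]{om}.
\end{proof}

\begin{lem}\label{unimod}
Let $U$ and $U'$ be unimodular sublattices of a lattice $L$, of rank $r$, with $FU\cong FU'$. Then $W=U\cap U'$ is unimodular or zero. If $W=0$, then $U$ and $U'$ are orthogonal. If $W$ has rank at least $r-1$, then some isometry from $U$ onto $U'$ is the identity on $W$.
\end{lem}
\begin{proof}
Both $U$ and $U'$ split $L$ \cite[82:15]{om}, so each is a sum of indecomposable components of $L$ \cite[105:1]{om}. This gives the first two assertions. In the last case, the orthogonal complements of $W$ in $U$ and $U'$ span isometric spaces of dimension at most $1$, by Witt's theorem. A line carries at most one unimodular lattice.
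\end{proof}

We shall need two families of binary lattices. Let $a\in\{1,2\}$ and $E=F(\sqrt{-a})$, and let $\chi$ be the character of $E/F$. With $Q(x)=x\bar x$, the order $\ring[\sqrt{-a}]$ is the lattice $\langle1,a\rangle$. For an ideal $\fA$ of $E$ prime to $2$, define a lattice $P(\fA)$ on $E$ by
$$P(\fA)_\p=\begin{cases}\ring_\p[\sqrt{-a}]&\text{if }\p\mid2,\\(\fA\bar\fA^{-1})_\p&\text{otherwise.}\end{cases}$$
It is unimodular at every nondyadic prime, and it contains $\fA\cap\ring[\sqrt{-a}]$ if $\fA$ is integral. Let $\mathscr C$ be the class group of $E$ modulo the classes of the ideals fixed by conjugation.

\begin{lem}\label{classes}
If $P(\fA)\cong P(\fA')$, then the classes of $\fA$ and $\fA'$ in $\mathscr C$ are equal or inverse to each other. Moreover,
$$|\mathscr C|\ge(2\pi)^{-d}\Delta^{1/2}L(1,\chi).$$
\end{lem}
\begin{proof}
By Hilbert's Theorem 90, an isometry of $E$ has the form $x\mapsto\mu\bar\mu^{-1}x$ or $x\mapsto\mu\bar\mu^{-1}\bar x$. The ideal generated by $P(\fA)$ is $\fA\bar\fA^{-1}$. So $\mu\fA\fA'^{-1}$ or $\mu\bar\fA\fA'^{-1}$ is fixed by conjugation, which proves the first assertion.

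If $t$ finite primes ramify in $E/F$, then $|\mathscr C|\ge2^{-t}h_E/h_F$. These primes are dyadic, hence wildly ramified, so the absolute discriminant of $E$ satisfies $\Delta_E\ge4^t\Delta^2$. The class number formula gives $h_E/h_F\ge(2\pi)^{-d}(\Delta_E/\Delta)^{1/2}L(1,\chi)$.
\end{proof}

\section{The Case of Rank at Least Three}

\subsection{Subtracting squares}
In this subsection $n\ge1$ is arbitrary. Let $g(k)$ be the least integer such that every sum of squares of linear forms over $\z$ in $k$ variables is a sum of $g(k)$ of them. Beli, Chan, Icaza and Liu \cite{bcil} proved that
\begin{equation}\label{waring}
g(k)\le\exp(c_0\sqrt k)
\end{equation}
for an absolute constant $c_0$. The way we apply this over $\ring$ is taken from \cite{ky1,kry}.

\begin{prop}\label{descent}
Suppose that $L$ represents all $C$-reduced lattices of rank $n$. Suppose also that $L$ contains mutually orthogonal vectors $w_1,\dots,w_m$ with $Q(w_i)=\beta$ for all $i$, where
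$$0\prec\beta\preceq C\quad\text{and}\quad m\ge C^2dn+g(dn).$$
Then $L$ is $n$-universal.
\end{prop}
\begin{proof}
Let $N$ be a lattice of rank $n$. If $0\ne z\in N^\#$ and $Q(z)\prec1/C$, then $Q(x)-\beta B(x,z)^2$ is again a positive definite integral form on the module $N$. Its volume is $(1-\beta Q(z))\vol(N)$, which has smaller norm than $\vol(N)$. After finitely many such steps we obtain
$$Q=Q_0+\beta\sum_j\ell_j^2,\qquad\ell_j\in\operatorname{Hom}_\ring(N,\ring),$$
where $N_0=(N,Q_0)$ is $C$-reduced. Write the $\ell_j$ in a $\z$-basis of $\operatorname{Hom}_\ring(N,\ring)$ and treat the $dn$ basis elements as variables. We see that the sum can be rewritten with $g(dn)$ terms.

Let $\varphi:N_0\longrightarrow L$ be a representation. The orthogonal projection of $w_i$ on $\varphi(FN_0)$ is $\varphi(z_i)$ for some $z_i\in N_0^\#$. In each real embedding, Bessel's inequality applied to an orthonormal basis of this $n$-dimensional space gives $\sum_iQ_0(z_i)\le n\beta$. Hence $\sum_i\trace(Q_0(z_i))\le Cdn$. If $z_i\ne0$, then some conjugate of $Q_0(z_i)$ is at least $1/C$. So at most $C^2dn$ of the $z_i$ are nonzero, and we may assume that $w_1,\dots,w_{g(dn)}$ are orthogonal to $\varphi(N_0)$. Then $x\mapsto\varphi(x)+\sum_j\ell_j(x)w_j$ is a representation of $N$ by $L$.
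\end{proof}

\begin{cor}\label{manyroots}
There is an absolute constant $c_1$ with the following property. If $L$ represents all $2$-reduced lattices of rank $n$ and has at least $\exp(c_1\sqrt{dn})$ roots, then $L$ is $n$-universal.
\end{cor}
\begin{proof}
The reflection in a root preserves $L$. So, in a fixed real embedding, the roots of $L$ form the root system of a finite reflection group. By the classification \cite[Chapter 2]{hu}, an irreducible component of rank $r\ne2$ has at most $8r^2$ roots. A component of rank $2$ has $2k$ roots, where $2\cos(\pi/k)\in F$ and hence $k\le4d^2$.

The Coxeter graph of a component is a tree, so at least half of its simple roots are mutually orthogonal. Therefore a lattice with $M$ roots has $m$ mutually orthogonal roots, where $M\le8d^2(2m)^2$. Now apply Proposition \ref{descent} with $\beta=C=2$, together with \eqref{waring}.
\end{proof}

\subsection{Producing roots}
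The lattices in the next proof come from Construction A of \cite[Chapter 7]{cs}, applied to codes over $\ring/2\ring$.

\begin{lem}\label{codes}
Let $n\ge3$. If $L$ represents all $2$-reduced lattices of rank $n$, then $L$ has at least $2^{dn/18}$ roots.
\end{lem}
\begin{proof}
Put $k=\lfloor n/3\rfloor$ and $K=\ring w_1\perp\cdots\perp\ring w_{3k}$, where $Q(w_i)=2$. For a symmetric $k\times k$ matrix $S$ over $\ring$, let $G_S$ be the $k\times3k$ matrix $(I\mid I+S\mid S)$. Then
\begin{equation}\label{code}
G_SG_{S'}^{\mathsf T}\equiv S-S'\pmod2.
\end{equation}
Let $N_S$ be generated by $K$ and the vectors $\frac12\sum c_iw_i$, where $(c_i)$ runs through the rows of $G_S$. The inner product of two such vectors is $\frac12\sum c_ic_i'$, so $N_S$ is integral by \eqref{code}. It is $2$-reduced because $N_S^\#\subseteq K^\#$ and $2Q(K^\#)\subseteq\ring$. Choose a representation $\varphi_S:N_S\longrightarrow L$.

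If $\varphi_S$ and $\varphi_{S'}$ agree on $K$, then $N_S+N_{S'}$ embeds in $L$ and so is integral. By \eqref{code}, this forces $S\equiv S'\pmod2$. The restriction of $\varphi_S$ to $K$ is determined by $3k$ roots of $L$. So the number $M$ of roots satisfies $M^{3k}\ge2^{dk(k+1)/2}$, and $M\ge2^{d(k+1)/6}\ge2^{dn/18}$.
\end{proof}

This leaves the fields of bounded degree. For them we use unimodular sublattices, in the spirit of \cite{oh,pvyy}.

\begin{lem}\label{ternary}
If $L$ represents all ternary unimodular lattices, then $L$ has at least $\Delta^{1/2-o(1)}$ roots, as $\Delta\to\infty$ with $d$ fixed.
\end{lem}
\begin{proof}
Take $a=2$. The orthogonal complement of the root $w=(1,1,0)$ in $\langle1,1,1\rangle$ is $\langle1,2\rangle$. Let $U(\fA)$ be the lattice which agrees with $\langle1,1,1\rangle$ at the dyadic primes and with $\ring w\perp P(\fA)$ at the others. It is unimodular, $\ring w$ is primitive in it, and the orthogonal complement of $w$ in it is $P(\fA)$.

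Suppose that representations of $U(\fA)$ and $U(\fA')$ by $L$ send $w$ to the same root. The intersection of their images is unimodular and $\ring w$ is not, so this intersection has rank at least $2$. By Lemma \ref{unimod}, $P(\fA)\cong P(\fA')$. Thus $L$ has at least $|\mathscr C|/2$ roots. The Brauer--Siegel theorem for fields of fixed degree \cite{br} gives $L(1,\chi)=\Delta^{o(1)}$, and Lemma \ref{classes} completes the proof.
\end{proof}

\begin{thm}\label{higher}
For all but finitely many pairs $(F,n)$ with $n\ge3$, every lattice which represents all $2$-reduced lattices of rank $n$ is $n$-universal.
\end{thm}
\begin{proof}
If $dn$ exceeds an absolute constant, combine Lemma \ref{codes} with Corollary \ref{manyroots}. For each of the finitely many remaining pairs $(d,n)$, Lemma \ref{ternary} and Corollary \ref{manyroots} cover all large $\Delta$. Only finitely many fields have bounded discriminant.
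\end{proof}

\section{The Binary Case}\label{binarysec}

\subsection{Prime ideals of small norm}
The following was proved for Dirichlet $L$-functions in \cite{oa}. For arbitrary number fields see \cite{liu} and the references there.
\begin{quote}
(Z)\quad There is an absolute constant $\theta_0<1$ such that no Hecke $L$-function of finite order, over any number field, vanishes in $\operatorname{Re}s>\theta_0$.
\end{quote}
Fix $\theta$ with $\max(\theta_0,\frac12)<\theta<1$. Let $K$ be a number field of absolute discriminant $\Delta_K$, and let $\psi$ be a character of its ray class group modulo $4$ and the real places. By (Z), the truncated explicit formula \cite{lo}, and the bound $[K:\q]\ll\log(3\Delta_K)$, we have
\begin{equation}\label{pnt}
\sum_{\norm(\p)\le X,\ \p\nmid2}\psi(\p)\log\norm(\p)=\delta_\psi X+O\big(X^\theta\log(3\Delta_K)\big)
\end{equation}
for $X\ge2$, with an absolute implied constant. Here $\delta_\psi$ is $1$ if $\psi$ is trivial and $0$ otherwise. We use (Z) only through \eqref{pnt}.

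\subsection{Large root discriminant}
Let $q\in F$ be totally positive and congruent to $1$ modulo $4$ at every dyadic prime. Let $\fa$ be a fractional ideal prime to $2$ such that $\qq=q\fa^2$ is integral. On the plane with orthogonal basis $w,y$, where $Q(w)=2$ and $Q(y)=2q$, define
$$N(q,\fa)=\left\{\tfrac12(aw+by):a\in\ring,\ b\in\fa,\ a\equiv b\ (\mathrm{mod}\ 2)\right\}.$$
The inner product of two of its vectors is $(aa'+qbb')/2$, which lies in $\ring$. So $N(q,\fa)$ is a lattice, and $w$ is a root of it.

Call an integral ideal $\fb$ \emph{special} if there are $\rho\in F$ and an integral ideal $\fc$ such that
\begin{equation}\label{special}
0\prec\rho\preceq1\quad\text{and}\quad\rho\ring=\fc^2\fb^{-1}.
\end{equation}
A product of special ideals is special.

\begin{lem}\label{share}
\textup{(a)} If $N(q,\fa)$ is not $2$-reduced, then $\qq$ is special and $\qq\ne\ring$.

\textup{(b)} Suppose that representations of $N(q,\fa)$ and $N(q',\fa')$ by $L$ send the distinguished roots to the same vector. Then \eqref{special} holds for $\fb=\qq\qq'$ with some $\rho\in qq'F^{\times2}$.
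\end{lem}
\begin{proof}
(a) Let $z=\frac12(aw+by)$ be a nonzero vector in the dual with $Q(z)\prec\frac12$. Then $a=B(z,w)\in\ring$ and $a^2+qb^2\prec1$, so $a=0$. Pairing $z$ with $N(q,\fa)$ shows that $\fc=qb\fa$ is integral. Take $\rho=qb^2$. Since $0\prec\rho\prec1$, it is not an integer, and so $\qq\ne\ring$.

(b) Regard both lattices as sublattices of $L$, and put $\gamma=B(y,y')/2$. The integrality of $L$ gives $aa'+\gamma bb'\in2\ring$ for all admissible $(a,b)$ and $(a',b')$. Hence $\fc=\gamma\fa\fa'$ is integral, and the choice $a=a'=1$ shows that $\gamma\ne0$. By the Cauchy--Schwarz inequality we may take $\rho=\gamma^2/(qq')$.
\end{proof}

The main point is that a product of two small primes is rarely special. In the rest of this subsection, $c$ denotes an absolute constant greater than $1$, which may change from one occurrence to the next.

\begin{lem}\label{edges}
Let $X=\Delta^{1/4}\ge2$. The number $e$ of ordered pairs $(\p,\p')$ of distinct primes of norm at most $X$ such that $\p\p'$ is special satisfies $e\le c^dX^{8/5}$.
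\end{lem}
\begin{proof}
Let $\nu(\fb,r)$ be the number of elements of the fractional ideal $\fb$ whose conjugates all lie in $(-r,r)$. The function $\big(\sin(\pi x/2r)/(\pi x/2r)\big)^2$ is at least $4/\pi^2$ on this interval, and its Fourier transform is $2r\max(0,1-2r|\xi|)$. So Poisson summation gives
\begin{equation}\label{poisson}
\nu(\fb,r)\le\frac{(\pi^2r/2)^d}{\norm(\fb)\Delta^{1/2}}\;\nu\Big(\fb^{-1}\fd^{-1},\frac1{2r}\Big).
\end{equation}
Since $\nu(\ring,1)=1$, it follows that $\nu(\fd^{-1},\frac12)\le c^d\Delta^{1/2}$. For each nonzero $x$ counted here, the ideal $x\fd$ has norm less than $\Delta$, and hence at most $\log_2\Delta$ prime divisors. There are at most $dX$ primes of norm at most $X$. Summing \eqref{poisson} over all pairs of distinct such primes, we obtain
\begin{equation}\label{average}
\sum_{\p\ne\p'}\nu\big((\p\p')^{-1},2\big)\le\frac{c^dX^2}{\Delta^{1/2}}\Big(d^2X^2+\Delta^{1/2}(\log_2\Delta)^2\Big)\le c^dX^{21/10}.
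\end{equation}

For each of the $e$ pairs, choose $\rho$ and $\fc$ as in \eqref{special}. The \emph{type} of the pair consists of $\fc$ and the $d$ nonnegative integers $k_\sigma=\lfloor-\log_2\rho^\sigma\rfloor$, one for each embedding $\sigma$. Taking norms in \eqref{special} gives $\norm(\fc)\le X$ and $\sum k_\sigma\le2\log_2X$. With $\varepsilon=1/30$, the number of types is therefore at most
$$X^{1+\varepsilon}\zeta(1+\varepsilon)^d\cdot X^{2\varepsilon}(1-2^{-\varepsilon})^{-d}\le c^dX^{11/10}.$$

If $(\p,\p')$ and $(\p_1,\p_1')$ have the same type, then $\rho/\rho_1$ generates $\p_1\p_1'(\p\p')^{-1}$, and all its conjugates lie in $(0,2)$. Given $(\p,\p')$, this element determines $(\p_1,\p_1')$ up to order. So the number of coincidences of type is at most twice the sum in \eqref{average}. By the Cauchy--Schwarz inequality, $e^2\le c^dX^{11/10}X^{21/10}$.
\end{proof}

\begin{prop}\label{large}
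There is an absolute constant $R>1$ such that, if $\Delta\ge R^d$, every lattice $L$ which represents all $2$-reduced binary lattices is $2$-universal.
\end{prop}
\begin{proof}
Put $X=\Delta^{1/4}$ and $\eta=\min(\frac1{20},\frac{1-\theta}2)$. We show that $L$ has at least $X^\eta$ roots when $R$ is large. Since $X^\eta\ge R^{d\eta/4}$, the proposition then follows from Corollary \ref{manyroots}. Let $h_2$ be the order of the class group of $F$ modulo squares.

Suppose first that $h_2\ge X^\eta$. By class field theory, there are $h_2$ square classes $q$ for which $F(\sqrt q)/F$ is unramified at all places. Each has a totally positive representative $q$ which is congruent to $1$ modulo $4$ at the dyadic primes, and $q\fa^2=\ring$ for some $\fa$. By Lemma \ref{share}(a), $L$ represents each $N(q,\fa)$. The only integer $\rho$ with $0\prec\rho\preceq1$ is $1$. So Lemma \ref{share}(b) shows that the resulting $h_2$ roots of $L$ are distinct.

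Now suppose that $h_2<X^\eta$. Let $\Gamma$ be the quotient by squares of the ray class group modulo $4$ and the real places, so that $|\Gamma|\le8^dX^\eta$. Let $\mathscr P$ be the set of nondyadic primes of norm at most $X$ which are trivial in $\Gamma$. By \eqref{pnt},
$$\sum_{\p\in\mathscr P}\log\norm(\p)=\frac X{|\Gamma|}+O(X^\theta\log\Delta).$$
Since $1-\theta-\eta\ge\eta$, the right side is at least $X/(2|\Gamma|)$ when $R$ is large. Hence $c^{-d}X^{9/10}\le|\mathscr P|\le dX$.

Join two distinct primes in $\mathscr P$ by an edge if their product is special. By Lemma \ref{edges} and Tur\'an's theorem, this graph has an independent set of size at least
$$\frac{|\mathscr P|^2}{e+|\mathscr P|}\ge c^{-d}X^{1/5}\ge X^\eta+1,$$
again for large $R$. Write each prime in this set as $q\fa^2$, with $q$ and $\fa$ as at the beginning of the subsection. By Lemma \ref{share}(a), at most one of the lattices $N(q,\fa)$ fails to be $2$-reduced, since two of them would give an edge. The others are represented by $L$, and their distinguished roots have distinct images by Lemma \ref{share}(b).
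\end{proof}

\subsection{Small root discriminant}
Here we give up on roots, and find a short vector common to many unimodular lattices instead. The use of small primes to expand subsets of a class group is as in \cite{jmv}.

\begin{prop}\label{small}
Let $R>1$. If $\Delta<R^d$ and $d$ is large in terms of $R$, then every lattice $L$ which represents all $3R$-reduced binary lattices is $2$-universal.
\end{prop}
\begin{proof}
Take $a=1$, so that $E=F(\sqrt{-1})$ and every $P(\fA)$ is unimodular. Put $Y=d^{2/(1-\theta)}$. Both $\log\Delta$ and $\log\Delta_E$ are $O(d)$, and we let $d\to\infty$.

We first bound $|\mathscr C|$ from below. By \eqref{pnt} and partial summation, the primes of norm greater than $Y$ contribute $O(dY^{\theta-1})=o(1)$ to $\log L(1,\chi)$. Thus
$$L(1,\chi)\ge\frac1{2\Pi},\qquad\text{where }\Pi=\prod_{\norm(\p)\le Y}\Big(1+\frac1{\norm(\p)}\Big).$$
The unconditional discriminant bound of Odlyzko and Poitou \cite{po}, with the test function $f(x)=\max(0,1-|x|/\sqrt d)$, reads
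$$\log\Delta\ge d\log(4\pi e^{1+\gamma})+4\sum_\p\frac{\log\norm(\p)}{\norm(\p)+1}f(\log\norm(\p))-O(\sqrt d).$$
Here $\gamma$ is Euler's constant and $4\pi e^{1+\gamma}>60.8$. For $2\le k\le Y$ we have $f(\log k)\ge0.9$ and $3.6(\log k)/(k+1)\ge2\log(1+1/k)$. Hence $\Delta\ge60^d\,\Pi^2$, and Lemma \ref{classes} gives
$$|\mathscr C|\ge\tfrac12\big(\sqrt{60}/2\pi\big)^d\ge\tfrac12(1.2)^d.$$

Let $\fP$ be a random nondyadic prime of $E$ of norm at most $Y$, chosen with probability proportional to $\log\norm(\fP)$. By \eqref{pnt} for $E$, the mean of $\psi(\fP)$ is $o(1)$, uniformly over the nontrivial characters $\psi$ of $\mathscr C$. So, by Parseval's identity, for every $Z\subseteq\mathscr C$ the mean of $|Z\cap[\fP]Z|$ is at most $|Z|^2/|\mathscr C|+o(|Z|)$. If $|Z|\le|\mathscr C|/4$, it follows that $|Z\cup[\fP]Z|\ge\frac32|Z|$ for some $\fP$.

Put $k=\lceil d^{2/3}\rceil$, so that $2^k\le|\mathscr C|/4$. Applying the last observation $k$ times, we obtain primes $\fP_1,\dots,\fP_k$ such that the divisors of $\fA=\fP_1\cdots\fP_k$ occupy at least $(3/2)^k$ classes of $\mathscr C$. So there are $m\ge\frac12(3/2)^k$ pairwise nonisometric lattices $P(\fA')$ with $\fA'\mid\fA$.

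All these lattices contain $\fA\cap\ring[\sqrt{-1}]$, whose covolume is at most $Y^k\Delta\le(2R)^d$. The region $Q(x)\preceq3R$ has volume $(3\pi R)^d>4^d(2R)^d$. By Minkowski's theorem, the $m$ lattices have a common nonzero vector $x$ with $\beta=Q(x)\preceq3R$. They are all represented by $L$, and their images are mutually orthogonal by Lemma \ref{unimod}. So $L$ has $m$ mutually orthogonal vectors with $Q$-value $\beta$. By \eqref{waring}, $m\ge18R^2d+g(2d)$ for large $d$, and Proposition \ref{descent} applies.
\end{proof}

\section{The Uniform Finiteness Theorem}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. For every totally real field $F$ and every $n\ge2$, a lattice is $n$-universal if and only if it represents all $C$-reduced lattices of rank $n$.
\end{thm}
\begin{proof}
Let $R$ be as in Proposition \ref{large}. By Theorem \ref{higher} and Propositions \ref{large} and \ref{small}, every $C\ge3R$ works outside a fixed finite set of pairs $(F,n)$. Each exceptional pair has a finite $n$-universality criterion set by \cite[Theorem 5.7]{co}. Take $C$ so large that all the lattices in these sets are $C$-reduced.
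\end{proof}

The last step gives no numerical value for $C$. Combining the theorem with Lemma \ref{volume}, we obtain

\begin{cor}\label{det}
For every $F$ and every $n\ge2$, the lattices $N$ of rank $n$ with $\norm(\vol(N))\le(Cn)^{dn}\Delta^n$ make up an $n$-universality criterion set.
\end{cor}

To show that the exponent is sharp we use vectors of trace $1$ with respect to the codifferent, as in \cite{ya}.

\begin{prop}\label{sharp}
For each $n$ there are $c(n)>0$ and infinitely many real quadratic fields over which every finite $n$-universality criterion set contains a lattice whose volume has norm at least $c(n)\Delta^n$.
\end{prop}
\begin{proof}
Fix a symmetric $n\times n$ matrix $A$ over $\z$ with no zero entry and with distinct integer eigenvalues $\lambda_i\ge2$. One is obtained by conjugating $\operatorname{diag}(2,\dots,n+1)$ by a generic rational orthogonal matrix and clearing denominators. By the sieve for squarefree values of quadratic polynomials, there are infinitely many odd $k$ for which $D=k^2+1$ is squarefree and the largest square dividing $\prod(D-\lambda_i^2)$ is bounded in terms of $n$.

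Let $F=\q(\sqrt D)$, so that $\Delta=4D$. The unit $\epsilon=k+\sqrt D$ has norm $-1$. For large $k$, the matrix $\epsilon(\sqrt D\,I+A)$ is therefore the Gram matrix of a basis $x_1,\dots,x_n$ of a lattice $N$. We have $\norm(\vol(N))=\prod(D-\lambda_i^2)$. So the volume of any lattice of rank $n$ containing $N$ has norm at least $c(n)\Delta^n$.

The element $\delta=(2\epsilon\sqrt D)^{-1}$ is totally positive and lies in $\fd^{-1}$, so $\trace(\delta Q(x))\ge1$ for every nonzero vector $x$ of any lattice. Equality holds for each $x_i$. The orthogonal sum of the members of a finite criterion set is $n$-universal, so it represents $N$. Each $x_i$ must then be mapped into a single summand. Since no two of the $x_i$ are orthogonal, one summand represents $N$.
\end{proof}

\section{The Unary Case}

We construct an integer $\alpha\succ m$, with $m$ arbitrarily large, whose only decompositions are $\alpha=a+(\alpha-a)$ with $a\in\z$. We then represent $a$ and $\alpha-a$ by vectors which cannot be combined.

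Fix a positive nonsquare integer $m$. Let $\mathscr N$ be the set of nonsquares in $\{1,\dots,m\}$, put $r=3|\mathscr N|$, and partition $\{1,\dots,r\}$ into triples $J_a$ indexed by $a\in\mathscr N$. We shall use the following consequence of taking traces: if a sum of squares of totally real integers equals $1$, then exactly one of them is nonzero.

\begin{lem}\label{base}
There are a totally real field $K$, in which all primes up to $m$ are unramified, and $\xi_1,\dots,\xi_r\in\ring_K$ with the following properties.
\begin{enumerate}
\item[(a)] If $x\in\ring_K$ and $0\preceq x\preceq m+\frac34+\frac23\sum_i\xi_i^2$, then $x\in\{0,1,\dots,m\}$.
\item[(b)] For $a\in\mathscr N$, the equation
$$2x^2+\sum_{i\in J_a}y_i^2=2a+\sum_{i\in J_a}\xi_i^2$$
has no solution in $\ring_K$ with $y_i\equiv\xi_i\pmod2$ for all $i\in J_a$.
\end{enumerate}
\end{lem}
\begin{proof}
We construct $K_j=\q(\xi_1,\dots,\xi_j)$ by induction, so that (a) and (b) hold over $K_j$ with all indices restricted to $i\le j$, and with $\frac34+2^{-j-3}$ in place of $\frac34$. This is true for $K_0=\q$.

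Given $K_{j-1}$, let $\xi=\xi_j$ be a root of $T^3-bT-1$, where $4b^3-27$ is squarefree and prime to $m!$ and to the discriminant of $K_{j-1}$. There are arbitrarily large such $b\in\z$, by the theorem on squarefree values of cubic polynomials \cite{ho} applied to a suitable arithmetic progression. Since the discriminants are coprime, $1,\xi,\xi^2$ is an integral basis of $K_j$ over $K_{j-1}$.

Let $b\to\infty$ with $K_{j-1}$ fixed. The conjugates of $\xi$ are $t_0=o(1)$ and $t_\pm=\pm\sqrt b+o(1)$. For an integer $x=x_0+x_1\xi+x_2\xi^2$, Lagrange interpolation gives, over each embedding of $K_{j-1}$,
\begin{equation}\label{interp}
x_2=\frac{x(t_+)}{(2+o(1))b}+\frac{x(t_-)}{(2+o(1))b}-\frac{x(t_0)}{(1+o(1))b}.
\end{equation}

If $x$ is as in (a), then the conjugates of $x_2$ lie in $[-o(1),\frac23+o(1)]$, so $x_2=0$. From $x(t_\pm)\ge0$ and $x(t_0)=O(1)$ we see that the conjugates of $x_1$ are $o(1)$, so $x_1=0$. Evaluating at $t_0$ now reduces (a) to its counterpart over $K_{j-1}$.

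Consider a solution of the equation in (b). The conjugates of the unknowns are $O(\sqrt b)$, so their coefficients of $\xi^2$ vanish by \eqref{interp}. If $j\notin J_a$, the conjugates are even $O(1)$, and the solution lies in $K_{j-1}$, which is impossible. If $j\in J_a$, let $x'$ and $y_i'$ be the coefficients of $\xi$ in the unknowns. Comparing coefficients of $\xi^2$ gives $2x'^2+\sum y_i'^2=1$. Since $y_j'\equiv1\pmod2$, we get $y_j'=\pm1$, and the other coefficients vanish. Comparing coefficients of $\xi$ then gives $y_j=\pm\xi$. Cancelling this term leaves a solution over $K_{j-1}$, which is again impossible.
\end{proof}

\begin{thm}\label{unary}
For every $C\ge2$ there are a totally real field $F$ and a lattice over $F$ which represents all $C$-reduced lattices of rank $1$, but not all totally positive integers of $F$.
\end{thm}
\begin{proof}
Take $m>C$, and let $K$ and the $\xi_i$ be as in Lemma \ref{base}. Put $h=[K:\q]$ and $s=m+\frac12+\frac23\sum\xi_i^2$.

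\emph{The field.} We claim that for arbitrarily large $t\in\z$ there is $u\in\ring_K$ such that all conjugates of $u/t-s$ lie in $(-\frac18,\frac18)$, and the $m+2$ elements
\begin{equation}\label{sqfree}
t^2-4u,\qquad u-ta+a^2\quad(0\le a\le m)
\end{equation}
generate squarefree ideals prime to $m!$.

Fix $p_0\ge m$ and take $t\equiv1\pmod{p_0!}$. Restrict $u$ to a residue class for which $T^2-T+u$ is irreducible modulo every prime of $K$ dividing $p_0!$. Then the elements \eqref{sqfree} are prime to $p_0!$, and there are $\gg t^h$ choices of $u$. For any other prime $\p$, divisibility by $\p^2$ excludes at most $m+2$ classes modulo $\p^2$. These contain $O(t^h\norm(\p)^{-2}+1)$ of the choices, uniformly in $\p$. The elements \eqref{sqfree} are nonzero and have norm $O(t^{2h})$, so only $o(t^h)$ primes $\p$ are involved. Hence the proportion of excluded $u$ is at most $(m+2)\sum_{\p\nmid p_0!}\norm(\p)^{-2}+o(1)$. This is less than $1$ for large $p_0$, which proves the claim.

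Let $\alpha$ be a root of $T^2-tT+u$ and put $F=K(\alpha)$. From now on $t\to\infty$ with $K$ fixed. Over each embedding of $K$, one conjugate of $\alpha$ is within $\frac14$ of $s$ and the other is $t+O(1)$. By the claim, $F$ is a totally real quadratic extension of $K$ with $\ring=\ring_K[\alpha]$, the primes up to $m$ are unramified in $F$, and the ideals $(\alpha-a)\ring$ are squarefree for $0\le a\le m$.

Suppose that $0\preceq x\preceq\alpha$, where $x=x_0+x_1\alpha$ with $x_0,x_1\in\ring_K$. The conjugates of $x_1$ lie in $[-o(1),1+o(1)]$, so $x_1(1-x_1)=0$. Thus $x$ or $\alpha-x$ lies in $\ring_K$, and Lemma \ref{base}(a) gives
\begin{equation}\label{interval}
\{x\in\ring:0\preceq x\preceq\alpha\}=\{a,\ \alpha-a:a=0,1,\dots,m\}.
\end{equation}

\emph{A lattice which misses $\alpha$.} Let $e_0,\dots,e_3$ be an orthogonal basis of $\langle1,2,2,2\rangle$. Adjoin mutually orthogonal basis vectors $v_a$, for $a\in\mathscr N$, such that $Q(v_a)=\alpha-a$, $B(v_a,e_0)=0$, and $B(v_a,e_1),B(v_a,e_2),B(v_a,e_3)$ are the three $\xi_i$ with $i\in J_a$. Call the resulting free module $M$.

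Let $\bar v_a$ be the projection of $v_a$ on the span of the $e_k$, so that $Q(\bar v_a)=\frac12\sum_{i\in J_a}\xi_i^2$. For $w=\sum b_ke_k$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{positive}
Q\Big(w+\sum c_av_a\Big)\succeq Q\Big(w+\sum c_a\bar v_a\Big)+\Big(\alpha-m-\frac12\sum\xi_i^2\Big)\sum c_a^2.
\end{equation}
The coefficient of $\sum c_a^2$ is $\succeq\frac14$, so $M$ is positive definite. It represents every positive rational integer, because $\langle1,2,2,2\rangle$ does. It also represents $\alpha-a$ for $1\le a\le m$: use $v_a$ if $a\in\mathscr N$, and $v_{a+1}+e_0$ if $a$ is a square.

Suppose that $Q(w+\sum c_av_a)=\alpha$. By \eqref{positive}, all conjugates of the $b_k$ and $c_a$ are $O(\sqrt t)$. Their coefficients of $\alpha$ then have conjugates $o(1)$, so the $b_k$ and $c_a$ lie in $\ring_K$. Comparing coefficients of $\alpha$ gives $\sum c_a^2=1$. Up to sign, the vector is therefore $w+v_a$ for some $a$, and $Q(w)+2B(w,v_a)=a$. This equation says that
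$$2b_0^2+\sum_{k=1}^3\big(2b_k+B(v_a,e_k)\big)^2=2a+\sum_{i\in J_a}\xi_i^2,$$
contrary to Lemma \ref{base}(b). So $M$ does not represent $\alpha$.

\emph{Adding the reduced lattices.} We finish by a device similar to one in \cite{kkr}. Let $L$ be the orthogonal sum of $M$ and one lattice from each of the finitely many classes of $C$-reduced unary lattices not represented by $M$. Then $L$ represents all $C$-reduced unary lattices.

Suppose that $L$ represents $\alpha$. Then one of the new summands $A$ represents a nonzero element of the set \eqref{interval}. If this element is $\alpha-a$, then $A\cong\langle\alpha-a\rangle$, because $(\alpha-a)\ring$ is squarefree. But $\langle\alpha-a\rangle$ is represented by $M$ if $a\ge1$, and $\langle\alpha\rangle$ is not $C$-reduced since $\alpha\succ C$. If the element is a rational integer with squarefree part $a_0\le m$, then $a_0\ring$ is squarefree. So $\langle a_0\rangle$ contains every integral lattice on the line $FA$, and $A$ is represented by $M$. Each case contradicts the choice of $A$.
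\end{proof}

The degree of $F$ in Theorem \ref{unary} grows with $C$. We do not know whether $(*)$ also fails for $n=1$ over fields of bounded degree.

\end{document}
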